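\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Finite speed of propagation, extinction and uniqueness for porous media equations driven by linear multiplicative white noise}
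\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the free boundary of nonnegative solutions to
$$dX=\partial_\xi^2(X^m)\,dt+X\,dW\quad\text{in }(0,\infty)\times(0,1),$$
where $m>1$ and $W$ is a space-time white noise. For every $m>1$, all such solutions propagate with finite speed and, although the diffusion is slow and the noise is linear, vanish in finite time. The survival probability has the sharp order $|X(0)|_{L^1}t^{-m/(m-1)}$. The proof rests on a local form of the rescaling $X=e^Wy$, which converts the roughness of the noise into absorption. For $m\ge2$ we deduce that $\{0<X\le\delta\}$ has expected measure $O(\delta^\kappa)$. As an application, nonnegative solutions are pathwise unique for an interval of exponents above the scaling critical value $m=2$.

\medskip\noindent\textbf{Keywords.} Stochastic porous media equation, white noise, rescaling, free boundary, pathwise uniqueness.

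\smallskip\noindent\emph{Mathematics Subject Classification:} Primary 60H15; Secondary 35K65, 35R35.
\end{abstract}

\section{Introduction}

The subject of this paper is the free boundary of the porous media equation under linear multiplicative space-time white noise. The main result is Theorem \ref{t1}, which gives finite speed of propagation and finite time extinction for all $m>1$. It comes from a local vanishing criterion, Proposition \ref{p1}. The same criterion shows that the region of small positive values is thin (Theorem \ref{t2}), and this leads to a uniqueness result (Theorem \ref{t3}).

Finite speed of propagation for stochastic porous media equations was first obtained by Barbu and R\"ockner \cite{BR12} and Gess \cite{G13}, through the rescaling $X=e^Wy$. Energy methods were developed by Fischer and Gr\"un \cite{FG} and, for conservative noise, by Gr\"un, Sauerbrey and Utley \cite{GSU}. These works concern spatially regular noise. For white noise, martingale solutions were constructed by Dareiotis, Gerencs\'er and Gess \cite{DGG}, and to our knowledge the behaviour of their support has remained open. Extinction under linear noise is known for fast and singular diffusions \cite{BDR,G15}. For the heat equation with white noise, compact support is known for sublinear noise coefficients \cite{MP92,K97}, whereas a linear coefficient gives strictly positive solutions \cite{M91}.

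Pathwise uniqueness for Lipschitz noise coefficients is stated as an open question in \cite{DGG}, whose uniqueness theorem excludes the linear coefficient. The exponent $m=2$ plays here the part that the H\"older exponent $3/4$ plays for the heat equation \cite{MP11,MMP14,LXY}; see Remark \ref{r2}. We show that, for nonnegative solutions, uniqueness holds beyond this value. For the heat equation, the relevance of the size of the free boundary to uniqueness was pointed out in \cite{MMP17}; see \cite{N1,N2} for recent work on its nonnegative solutions.

Our starting point is the approach of Barbu and R\"ockner \cite{BR15}. They pass to the variable $y=e^{-W}X$, whose equation contains an absorption term $\mu y$, with $2\mu$ the pointwise variance of the noise. For white noise $e^{-W}$ has no meaning and $\mu=\infty$. We rescale instead by the average of $W$ over an interval of length $L$. This produces the absorption rate $\mu=1/(2L)$, and $L$ can be decreased as the solution becomes smaller.

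\section{Preliminaries}

We consider, on $\cO=(0,1)$, the equation
\begin{equation}\label{eq}
dX=(X^m)''\,dt+X\,dW,\qquad X=0\ \text{on }\partial\cO,\qquad X(0)=x,
\end{equation}
where primes denote derivatives in the space variable $\xi$. Our standing hypotheses are these.
\begin{itemize}
\item[(i)] \emph{$1<m<\infty$, and $x\in L^1(\cO)$ is deterministic and nonnegative.}
\item[(ii)] \emph{$W$ is a cylindrical Wiener process on $L^2(\cO)$, over a filtered probability space $(\Omega,\cF,(\cF_t),\PP)$ satisfying the usual conditions.}
\end{itemize}

\begin{definition}\label{d1}
A \emph{solution} to \eqref{eq} is a continuous adapted $H^{-1}(\cO)$-valued process $X\ge0$ such that $X\in L^{m+1}(\Omega\times(0,T)\times\cO)$ for all $T$ and
\begin{equation}\label{weak}
\la X(t),\varphi\ra=\la x,\varphi\ra+\int_0^t\la X^m,\varphi''\ra\,dt'+\int_0^t\la X\varphi,dW\ra
\end{equation}
for all $\varphi\in C^2(\overline\cO)$ vanishing on $\partial\cO$.
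\end{definition}

By the main theorem of \cite{DGG}, solutions exist on a suitable probability space. They are obtained there as limits of viscous equations with finitely many noise modes and Lipschitz coefficients $\sigma_n$. If one takes $\sigma_n(0)=0$ and nonnegative initial data, these approximations are nonnegative, by It\^o's formula for the squared $L^2$-norm of the negative part. Hence so is the limit. Our results apply to every solution, however it is constructed.

We extend $X$ by zero to $\R$, and $W$ by an independent white noise. By Lemma \ref{A1} in the Appendix, $X$ is then a subsolution in the following sense.

\begin{definition}\label{d2}
A \emph{subsolution} is an adapted process of finite nonnegative measures $X(t)$, carried by a fixed bounded interval and with a density in $L^{m+1}(\Omega\times(0,T)\times\R)$ for all $T$, such that, for each $0\le\varphi\in C^2(\R)$,
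\begin{equation}\label{sub}
t\mapsto\la X(t),\varphi\ra-\int_0^t\la X^m,\varphi''\ra\,dt'-\int_0^t\la X\varphi,dW\ra
\end{equation}
is right-continuous and nonincreasing.
\end{definition}

In particular, the total mass of a solution is a nonnegative supermartingale, so the state $0$ is absorbing. For a subsolution and a bounded stopping time $\tau$, Doob's inequality gives
\begin{equation}\label{doob}
\PP\Big(\sup_{t\le\tau}\la X(t),\varphi\ra>a\Big)\le\frac1a\,\E\Big[\la X(0),\varphi\ra+\int_0^\tau\la X^m,|\varphi''|\ra\,dt\Big].
\end{equation}
For a solution and an open set $B$, the map $t\mapsto X(t)(B)$ is lower semicontinuous, being a supremum of continuous functions.

The class of subsolutions is preserved by translations in space, by shifts to a bounded stopping time, by conditioning on an event in $\cF_0$, and by the scaling
\begin{equation}\label{scal}
X(t,\xi)\longmapsto r^{-1/(m-1)}X(rt,r\xi),
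\end{equation}
with the corresponding change of white noise. This scaling divides masses by $r^\alpha$. Here and below
$$\alpha=\frac m{m-1},\qquad \eps=\frac1{34\alpha}.$$

We can now describe the local rescaling. Let $I$ be an interval of length $L$ and let $\varphi\ge0$ be supported in $I$. Put
\begin{equation}\label{resc}
W_I(t)=\frac1L\la\one_I,W(t)\ra,\qquad \mu=\frac1{2L},\qquad y(t)=e^{-W_I(t)}\la X(t),\varphi\ra .
\end{equation}
The quadratic variation of $W_I$ has rate $2\mu$, and its covariation with $\la X,\varphi\ra$ has rate $2\mu\la X,\varphi\ra$. It\^o's product rule therefore yields
\begin{equation}\label{yeq}
dy+\mu y\,dt\le e^{-W_I}\la X^m,\varphi''\ra\,dt+dN,
\end{equation}
where $N$ is a local martingale. This is our substitute for the random differential equation of \cite{BR15}.

\paragraph{Notations.} $B_r(z)=(z-r,z+r)$, $B_r=B_r(0)$, and $|\cdot|_p$ is the $L^p$-norm in space. Given $T$, we write $\nu=\PP\otimes dt\otimes d\xi$ on $\Omega\times(0,T)\times\cO$. A set $J\times B$ is \emph{charged before $\tau$} if $X(t)(B)>0$ for some $t\in J$ with $0\le t<\tau$, and \emph{charged} if this holds with $\tau=\infty$. Unless otherwise indicated, constants depend only on $m$ and can be chosen uniformly for $m$ in compact subsets of $(1,\infty)$.

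\section{The main results}

\begin{theorem}\label{t1}
Let $m>1$ and let $X$ be a solution to \eqref{eq}.
\begin{itemize}
\item[\rm(a)] Almost surely, for all $\rho,T>0$ there is $h>0$ such that
$$\supp X(t')\subset\supp X(t)+[-\rho,\rho]\quad\text{whenever }0\le t\le T,\ t\le t'\le t+h.$$
\item[\rm(b)] For every $R>0$, with probability at least $1-C|x|_1R^{-\alpha}$,
$$X(t)=0\ \text{ for all }t\ge R,\qquad \supp X(t)\subset\supp x+[-R,R]\ \text{ for all }t\ge0.$$
In particular, $X$ vanishes in finite time, $\PP$-a.s.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t2}
For $m\ge2$ there is $\kappa=\kappa(m)\in(0,1)$, which can be taken constant for $2\le m\le3$, such that every solution satisfies
$$\nu\{0<X\le\delta\}\le C_T\,\delta^\kappa,\qquad\delta>0.$$
\end{theorem}

\begin{theorem}\label{t3}
There is $m_*>2$ such that, for $2<m<m_*$, any two solutions $X_1,X_2$ driven by the same noise, with initial data $x_1,x_2$, satisfy
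\begin{equation}\label{contr}
\E\big[(X_1(t)-X_2(t))^+(\cO)\big]\le|(x_1-x_2)^+|_1,\qquad t\ge0.
\end{equation}
In particular, solutions in the sense of Definition {\rm\ref{d1}} are pathwise unique.
\end{theorem}

By the Yamada--Watanabe theorem \cite{Ku}, equation \eqref{eq} then has a probabilistically strong solution. All three theorems rest on the following statement, which is proved in Section 4.

\begin{proposition}\label{p1}
Let $X$ be a subsolution, and let $\sigma\le\tau\le\sigma+r$ be bounded stopping times such that $X(t)(B_r(z))\le\eta r^\alpha$ for $\sigma\le t<\tau$. Then, outside an event whose conditional probability given $\cF_\sigma$ is at most $C_0\eta^\eps$,
$$X(t)(B_{r/2}(z))=0\quad\text{for }\sigma+r/2\le t<\tau.$$
On the event $\{X(\sigma)(B_r(z))=0\}$, the same holds for $\sigma\le t<\tau$.
\end{proposition}

We shall mostly use it in a multiplicative form. Set
$$Q_r(t,z)=[t-r/2,t)\times B_{r/2}(z),\qquad Q^*_r(t,z)=[t-r,t)\times B_r(z).$$

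\begin{corollary}\label{c1}
Let $X$ be a solution, and assume that $t\ge r$ or that $x=0$ on $B_r(z)$. Let $\tau$ be a stopping time with $X(t')(B_r(z))\le\eta r^\alpha$ for $(t-r)^+\le t'<\tau$. Then
$$\PP\big(Q_r(t,z)\text{ is charged before }\tau\big)\le C_0\eta^\eps\,\PP\big(Q_r^*(t,z)\text{ is charged before }\tau\big).$$
\end{corollary}

\begin{proof}
Let $\sigma=\inf\{t'\ge(t-r)^+:X(t')(B_r(z))>0\}$. The event on the right is $\{\sigma<\tau\wedge t\}\in\cF_\sigma$. Where $\sigma=t-r$, apply the first assertion of Proposition \ref{p1}. Elsewhere $X(\sigma)(B_r(z))=0$, by lower semicontinuity or by the assumption on $x$, and the second assertion applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
(a) Fix $z,R,T$ and a smooth $\zeta\ge0$ supported in $B_{2R}(z)$, with $\zeta=1$ on $B_R(z)$. Take $\varphi=\zeta$ in \eqref{sub}. The drift and the quadratic variation of the martingale have time derivatives in $L^p_{\rm loc}$ for some $p=p(m)>1$. Since the martingale is a time-changed Brownian motion, both integrals are locally H\"older continuous. So there is $a=a(m)>0$ such that, a.s., for all small $h$,
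\begin{equation}\label{hold}
\la X(t')-X(t),\zeta\ra\le h^a\quad\text{for }t\le T,\ t\le t'\le t+2h.
\end{equation}
Fix an integer $n>2/(a\eps)$, and let $r=R/(2n)$ and $h=2^{-j}\le r/2$. For an integer $0\le i\le T/h$, let $\sigma$ be the first time $\ge ih$ at which $\la X,\zeta\ra=0$. On $\{\sigma\le T\}$ put
\begin{align*}
\tau&=(\sigma+2h)\wedge\inf\{t\ge\sigma:\la X(t),\zeta\ra>h^a\},\\
\sigma_l&=\tau\wedge\inf\{t\ge\sigma:X(t)(B_{R-lr}(z))>0\},\qquad 0\le l\le n.
\end{align*}
Then $X(\sigma_l)$ vanishes on $B_{R-lr}(z)$. Cover $B_{R-(l+1)r}(z)$ by finitely many intervals $B_{r/2}(z')$ with $B_r(z')\subset B_{R-lr}(z)$. Proposition \ref{p1} gives
$$\PP(\sigma_{l+1}<\tau)\le C_{n,R}\,h^{a\eps}\,\PP(\sigma_l<\tau),\qquad\text{hence}\qquad \PP(\sigma_n<\tau)\le C_{n,R}\,h^2.$$
This is summable over $i$ and $j$. By the Borel--Cantelli lemma and \eqref{hold}, a.s., for all large $j$ and all $i$ with $\sigma\le T$, we have $\sigma_n=\tau=\sigma+2h$.

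Now suppose that $X(t)(B_{2R}(z))=0$ for some $t\le T$, and take $i=\lfloor t/h\rfloor$. Then $ih\le\sigma\le t$, so $X$ vanishes on $[t,t+h]\times B_{R/2}(z)$. To conclude, cover $[0,1]$ by finitely many intervals $B_{R/2}(z)$ with $R=\rho/3$, for rational $\rho$ and $T$.

(b) By \eqref{scal} we may take $R=1$, on an interval of arbitrary length. We may also assume that $0<\lambda:=|x|_1\le1/2$. Let $\tau=1\wedge\inf\{t:X(t)(\R)>1\}$. The supermartingale property and Lemma \ref{l1} below, with $B=\R$ and $\eta=1$, give
\begin{equation}\label{lin}
\PP(\tau<1)\le\lambda,\qquad \E\int_0^\tau\!\!\int_\R(X^m+X^{m+1})\,d\xi\,dt\le C\lambda.
\end{equation}
Let $r_n=2^{-n-4}$, and let $\mathcal G_n$ consist of the rectangles $Q_{r_n}(t,z)$ with
$$t,z\in\tfrac12r_n\mathbb Z,\qquad 0<t\le1,\qquad \max\{t,\dist(z,\supp x)\}\ge\tfrac12+4r_n.$$
Let $N_n$ be the expected number of rectangles in $\mathcal G_n$ which are charged before $\tau$. As the interval is bounded, $N_n=O(4^n)$.

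For $Q\in\mathcal G_n$, the part of $Q^*$ at nonnegative times is covered by rectangles of $\mathcal G_{n+1}$, and each of these is used for boundedly many $Q$. Put $\tau_z=\tau\wedge\inf\{t:X(t)(B_{r_n}(z))>\eta r_n^\alpha\}$. By \eqref{doob} and \eqref{lin},
$$\sum_{z\in\frac12r_n\mathbb Z}\PP(\tau_z<\tau)\le C\eta^{-1}\lambda r_n^{-2-\alpha}.$$
Applying Corollary \ref{c1} with $\tau_z$ and summing over $\mathcal G_n$, we get
$$N_n\le C\eta^\eps N_{n+1}+C\eta^{-1}\lambda r_n^{-3-\alpha}.$$
Fix $\eta$ with $C\eta^\eps\le2^{-4-\alpha}$ and iterate. This yields $N_0\le C\lambda$. If $\tau=1$ and no rectangle of $\mathcal G_0$ is charged, then $X$ vanishes identically just before time $1$, and hence afterwards. Moreover, its support never leaves $\supp x+[-1,1]$.
\end{proof}

\begin{remark}\label{r1}
The rate in (b) is sharp. Let $\supp x\subset[\frac14,\frac34]$, $R\le\frac18$ and $|x|_1\le R^\alpha/2$, and scale as above. By \eqref{lin} and H\"older's inequality, for $t<1$,
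$$\E\int_0^{t\wedge\tau}\!\!\!\int X^m\le C\lambda t^{1/m},\qquad \PP(\tau\le t)\le4\,\E\int_0^{t\wedge\tau}\!\!\!\int X^2\le C\lambda t^{1/\alpha}.$$
In \eqref{weak} take $0\le\varphi\le1$ with $\varphi=1$ on $\supp x$ and $|\varphi''|\le C$. Then
$$\lambda-C\lambda t^{1/m}\le\E\la X(t\wedge\tau),\varphi\ra\le\PP(X(t)\ne0)+\PP(\tau\le t).$$
In the original variables, $\PP(X(cR)\ne0)\ge\frac12|x|_1R^{-\alpha}$ for a small $c>0$.
\end{remark}

\begin{remark}\label{r2}
The role of $m=2$ can be seen heuristically from \eqref{scal}. Values of size $\delta$ are renewed in time $\delta^{m-1}$, so they contribute an error $\delta^{2-m}$ per unit area to an $L^1$ estimate. For the heat equation with noise $|X|^\gamma dW$, the same count gives $\delta^{4\gamma-3}$. Theorem \ref{t2} supplies the small area which offsets this divergence.

Theorem \ref{t3} is only a partial answer to the question of \cite{DGG}. It concerns nonnegative solutions, we do not compute $m_*$, and we make no claim about uniqueness for $m\ge m_*$.
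\end{remark}

\section{A local rescaling approach to equation \eqref{eq}}

We first show that a small mass produces a flux of higher order.

\begin{lemma}\label{l1}
Let $X$ be a subsolution, $B$ an open interval and $0<\eta\le1$. Let $\tau\le1$ be a stopping time with $X(t)(B)\le\eta$ for $t<\tau$. Put $\ell=\eta^{1/\alpha}$, $B'=\{\xi\in B:\dist(\xi,\partial B)>\ell\}$ and
$$\mathcal M=\E\Big[\one_{\{\tau>0\}}X(0)(B)+\int_0^\tau X(t)(B)\,dt\Big]\le2\eta.$$
Then
$$\E\int_0^\tau\!\!\int_{B'}X^{m+1}\le C\eta\,\mathcal M,\qquad \E\int_0^\tau\!\!\int_{B'}X^m\le C\eta^{1/\alpha}\mathcal M.$$
\end{lemma}

\begin{proof}
Let $I=(a,a+\ell)$ with $\overline I\subset B$. Write $p=(\xi-a)/\ell$ and $\tilde p=(\tilde\xi-a)/\ell$, and define
$$K(\xi,\tilde\xi)=\ell\,(p\wedge\tilde p)_+^{m+2}\,(1-p\vee\tilde p)_+^{m+2},\qquad g(\xi)=(p(1-p))_+.$$
This kernel vanishes outside $I\times I$. It satisfies $0\le K\le\ell$, $K(\xi,\xi)\le\ell g^2$ and
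$$\partial_\xi^2K=-(m+2)g^{m+1}\delta_{\xi=\tilde\xi}+k,\qquad 0\le k(\xi,\tilde\xi)\le C\ell^{-1}g(\xi)^m\one_I(\tilde\xi).$$
Let $X_n$ be spatial mollifications of $X$. Using \eqref{sub}, apply the product rule to $X_n(t,\xi)X_n(t,\tilde\xi)$. The nonincreasing parts contribute with a negative sign, because both factors are nonnegative. Stop at $\tau$, take expectations on $\{\tau>0\}$ and integrate against $K$. Since $X\in L^{m+1}$, we can let $n\to\infty$. With $Y=gX$ we obtain
$$2\,\E\int_0^\tau\!\!\int Y^{m+1}\le\ell\,\E\big[\one_{\{\tau>0\}}X(0)(\overline I)^2\big]+\E\int_0^\tau\!\!\int\Big(\frac{C\,X(t)(I)}\ell\,Y^m+\ell Y^2\Big).$$
For $t<\tau$ we have $X(t)(I)/\ell\le\eta^{1/m}$. Also $\ell=\eta^{(m-1)/m}$. By Young's inequality, the last integrand is at most $Y^{m+1}+C\eta Y$. The first estimate follows by summing over intervals $I$ of bounded overlap whose middle halves cover $B'$. The second follows from H\"older's inequality, as $X^m=(X^{m+1})^{1/\alpha}X^{1/m}$.
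\end{proof}

The rescaling enters in the next lemma.

\begin{lemma}\label{l2}
There is $\eta_0>0$ with the following property. Let $\eta\le\eta_0$, $d=\eta^\eps$ and $\frac12\le b\le1$. Let $X$ be a subsolution and $\tau\le1$ a stopping time with $X(t)(B_b)\le\eta$ for $t<\tau$. Then, with probability at least $1-Cd$,
$$X(t)(B_{b-d})\le\eta d\quad\text{for }d\le t<\tau.$$
If $X(0)(B_b)=0$, the same holds for $0\le t<\tau$.
\end{lemma}

\begin{proof}
We may assume that $\tau>0$. Since $\ell=d^{34}$, Lemma \ref{l1} gives
\begin{equation}\label{flux}
\E\int_0^\tau\!\!\int_{B_{b-\ell}}X^m\le C\eta d^{34}.
\end{equation}
Let $L=d^2$. Choose at most $C/L$ intervals $I_i\subset B_{b-\ell}$ of length $L$, and smooth $\varphi_i\ge0$ supported in $I_i$, such that
$$\one_{B_{b-d/2}}\le\sum_i\varphi_i\le1,\qquad\sum_i|\varphi_i''|\le Cd^{-4}.$$
Define $W_i=W_{I_i}$, $\mu$ and $y_i$ by \eqref{resc}, and put $t_*=32L\log(1/d)$. Then $e^{-\mu t_*}=d^{16}$, and $t_*\le d$ if $\eta_0$ is small. Let $\sigma$ be the first time at which some $|W_i|$ reaches $14\log(1/d)$. The Gaussian maximal inequality gives
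$$\PP(\sigma\le t_*)\le CL^{-1}d^{196/64}\le Cd.$$
Put $F=\{t_*<\tau\wedge\sigma\}$. Multiply \eqref{yeq} by $e^{\mu t}$, stop at $t_*\wedge\tau\wedge\sigma$ and sum over $i$. By Fatou's lemma and \eqref{flux},
$$\E\Big[\one_F\sum_iy_i(t_*)\Big]\le\eta d^{16}+Cd^{-14}d^{-4}\eta d^{34}\le C\eta d^{16}.$$
On $F$ we have $e^{W_i(t_*)}\le d^{-14}$, and so
$$\E\big[\one_F\,X(t_*)(B_{b-d/2})\big]\le C\eta d^2.$$

Now take $\one_{B_{b-d}}\le\varphi\le\one_{B_{b-d/2}}$ with $|\varphi''|\le Cd^{-2}$, and apply \eqref{doob} on $F$, from time $t_*$ on. The probability that $F$ occurs and that $\la X,\varphi\ra$ exceeds $\eta d$ during $[t_*,\tau)$ is at most
$$C(\eta d^2+\eta d^{32})/(\eta d)\le Cd.$$
There is nothing to prove on $\{\tau\le t_*\}$, so the first assertion follows. For the second, apply \eqref{doob} directly from time $0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
We use an iteration of De Giorgi type. By shifting, scaling and conditioning, we may take $\sigma=0$, $z=0$ and $r=1$, and replace conditional probabilities by probabilities. We may also assume that $\eta$ is small. Put
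$$\eta_k=\eta^{(1+\eps)^k},\qquad d_k=\eta_k^\eps,\qquad b_k=1-\sum_{j<k}d_j,\qquad t_k=\sum_{j<k}d_j.$$
(For the second assertion take $t_k=0$.) Then $\sum_kd_k\le2\eta^\eps\le1/2$. Let $\tau_0=\tau$ and
$$\tau_{k+1}=\tau_k\wedge\inf\{t\ge t_{k+1}:X(t)(B_{b_{k+1}})>\eta_{k+1}\}.$$
Lemma \ref{l2}, applied from time $t_k$ on, shows that $\PP(\tau_{k+1}<\tau_k)\le Cd_k$. So, with probability at least $1-C\eta^\eps$, all $\tau_k$ equal $\tau$. On this event $X(t)(B_{1/2})\le\eta_k$ for all $k$ and all $t\in[t_k,\tau)$, and $\eta_k\to0$.
\end{proof}

\section{The set of small values}

In this section $\cO$ may be any bounded interval. For $s,\ell>0$ and $w\in H^{-1}(\cO)$ define
\begin{equation}\label{F}
F(w)=\max\Big\{\la w,\varphi\ra-\frac s2\int_\cO(\varphi^2+\ell^2\varphi'^2)\,d\xi:\ \varphi\in H_0^1(\cO),\ 0\le\varphi\le1\Big\}.
\end{equation}
This is a Moreau--Yosida type regularization of $|w^+|_1$, used in the spirit of the Yamada--Watanabe functions. Let $\chi$ be the maximizer. By Lemma \ref{A2}, if $w\in L^2$ then $\chi\in H^2$, and the set $O=\{w=s\chi-s\ell^2\chi''\}$ has the following property:
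\begin{equation}\label{off}
\text{a.e. off }O,\quad\text{either }\chi=1\text{ and }w>s,\quad\text{or }\chi=0\text{ and }w<0.
\end{equation}
In particular, $\chi'=\chi''=0$ a.e. off $O$.

\begin{lemma}\label{l3}
There are $K\ge2$ and $0<c_0\le(2K)^{-2}$ such that the following holds. Let $X$ be a solution, $k>0$, $\ell\le|\cO|$ and $\ell k^{3-m}\le s^2\le c_0k^2$. Let $\chi$ and $O$ correspond to $w=\pm(X-k)$. Then
$$\int\Big[\one_O\Big(1+\frac{(X-k)^2}{s^2}+\frac{X^m}{k^m}\Big)+\ell^2\chi'^2+\ell^4\chi'^4\Big]d\nu\le C\nu\{|X-k|\le Ks\}+\frac{C\ell^2R_\pm}{sk^{m-1}},$$
where $R_+=|x|_1$ and $R_-=k|\cO|+2Tk^{m+1}/(s\ell)$.
\end{lemma}

\begin{proof}
Put $Z=k\pm s\chi\in[k/2,2k]$ and $e=(w-s\chi)\one_O=-s\ell^2\chi''$. Then
$$\pm\int X^m\chi''=\pm k^m[\chi']_{\partial\cO}-ms\int Z^{m-1}\chi'^2-\frac1{s\ell^2}\int_O(X^m-Z^m)(X-Z).$$
For the plus sign, the boundary term is nonpositive because $\chi\ge0$. For the minus sign, $X\ge0$ implies $\chi''\ge-k/(s\ell^2)$. Together with $\chi\le1$, this gives $|\chi'|\le k/(s\ell)$ at both endpoints. Therefore Lemma \ref{A2}, with $f=\pm X^m$ and $g=\pm X$, and the inequality $F\ge0$ yield
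$$c\int\Big[\Big(1+\frac Xk\Big)^{m-1}\frac{e^2}{s^2}+\ell^2\chi'^2\Big]d\nu\le\frac{\ell^2R_\pm}{sk^{m-1}}+\frac{\ell}{4s^2k^{m-1}}\int_OX^2\,d\nu.$$
On $O$ we have $X\le2k+|e|$, so the last term is at most $\int_O(2+c_0e^2/s^2)\,d\nu$. On $O\cap\{|X-k|>Ks\}$ we have $|e|\ge|X-k|/2\ge Ks/2$. Hence this part of the integral is absorbed by the left-hand side if $K$ is large and $c_0$ is small.

This proves all the bounds except that on $\chi'^4$. Integration by parts and $0\le\chi\le1$ give $\int\chi'^4\le9\int\chi''^2=9\int e^2/(s^2\ell^4)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Write $P(\delta)=\nu\{0<X\le\delta\}$. Fix $\delta\le1$ and apply \eqref{scal} with $r=\delta^{m-1}\le\delta$. In Steps 1--4, $X$ and $\nu$ refer to the rescaled solution on $(0,T/r)\times(0,1/r)$. Fix $\eta\le1$ with $32C_0\eta^\eps\le1$. Let $\vartheta\le\eta/40$ be a further parameter, on which the constants will not depend.

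\smallskip\emph{Step 1: notation.} For $j\ge0$, let $\chi_j$ and $O_j$ correspond to $w=k_j-X$, with $k_j=2^j/c_0$, $s=\sqrt{c_0}\,k_j\ge2^j$ and $\ell=1$. Put
\begin{gather*}
h_j=\one_{O_j}\big(1+(X/k_j)^m\big)+\chi_j'^2+\one_{\{\vartheta<X\le k_j\}},\\
\Pi=\frac{1+T}r+\vartheta^2\nu\{0<X\le\vartheta\}+\sum_{j\ge0}2^{-j}\nu\{\vartheta<X\le2k_j\}.
\end{gather*}
Lemma \ref{l3} gives $\sum_j2^{-j}\int h_j\,d\nu\le C\Pi$. We shall prove that
\begin{equation}\label{goal}
\nu\{0<X\le\vartheta\}\le C\Pi.
\end{equation}
Points within distance $10$ of the boundary of the space-time rectangle have measure at most $C\Pi$ and will be disregarded.

Two facts are needed. First, by \eqref{off},
\begin{equation}\label{f1}
X^p\one_{\{X>\vartheta\}}\le k_j^ph_j\quad\text{on }\{\chi_j>0\},\qquad p=1,m.
\end{equation}
Second,
\begin{equation}\label{f2}
\chi_j(t,\xi)=0\quad\text{implies}\quad X(t)(B_1(\xi))\ge2^j.
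\end{equation}
Indeed, $\chi_j'(\xi)=0$, and $s\chi_j''\le X-k_j/2$ on $\{\chi_j<1\}$. Let $(\xi,\xi+l)$ be the largest interval with $l\le1$ on which $\chi_j<1$. Then
$$s\chi_j(\xi+l)\le l\,X(t)(B_1(\xi))-k_jl^2/4.$$
Either $l=1$ or $\chi_j(\xi+l)=1$. As $s\le k_j/4$, both cases give $X(t)(B_1(\xi))\ge s$.

Finally, fix a $C^2$ function $\varphi$ with $0\le\varphi\le1$, $\varphi=1$ on $B_2$, $\varphi\ge\frac12$ on $B_3$, and $\varphi=(5-|\xi|)_+^3/16$ for $|\xi|\ge3$. Put $M_z(t)=\la X(t),\varphi(\cdot-z)\ra$.

\smallskip\emph{Step 2: transitions in space.} Let $\mathcal S$ be the set of $(\omega,t,z)$ with $\int_{B_5(z)}h_0\,d\xi\ge c_1$, where $c_1=\min\{1/20,\eta/(4k_0)\}$. Then $\nu(\mathcal S)\le C\Pi$. Off $\mathcal S$, the oscillation of $\chi_0$ on $B_5(z)$ is less than $1$. So one of the following holds.
\begin{itemize}
\item[(I)] $\chi_0>0$ on $B_5(z)$. Then $X(t)(B_5(z))\le10\vartheta+k_0c_1\le\eta/2$, by \eqref{f1}.
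\item[(II)] $\chi_0<1$ on $B_5(z)$. Then $X>k_0$ on $B_5(z)\setminus O_0$, and so $X(t)(B_{1/2}(z))>\eta$.
\end{itemize}

\emph{Step 3: transitions in time.} Let $U_z$ be the number of crossings of $[\eta/2,\eta]$ by $M_z$, in either direction. The process $e^{-M_z}$ is a continuous semimartingale with values in $[0,1]$ and drift
$$D_z=e^{-M_z}\int\big(\tfrac12\varphi^2X^2-\varphi''X^m\big)d\xi,$$
where $\varphi$ is centred at $z$. The upcrossing inequality gives $\E U_z\le C(1+\E\int D_z^+dt)$.

Off $B_3$ we have $\varphi''\ge\varphi^2$. Since $m\ge2$, the integrand is nonpositive there whenever $X\ge1$. Also $\varphi\ge1/16$ on $B_4$. Hence
$$D_z^+\le C\int_{B_5(z)}X^2\one_{\{X\le1\}}d\xi+C\int_{B_3(z)}e^{-X(t)(B_1(\xi))/16}X^m\one_{\{X>1\}}d\xi.$$
The first integrand is at most $\vartheta^2\one_{\{0<X\le\vartheta\}}+h_0$. For the second, let $j\ge0$ be the least integer with $X(t)(B_1(\xi))<2^j$. By \eqref{f2} and \eqref{f1}, the integrand is at most $Ce^{-2^j/32}k_j^mh_j\le C2^{-j}h_j$. Therefore $\int\E U_z\,dz\le C\Pi$.

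Now set
$$\mathcal B=\Big\{(\omega,t,z):X(t)(B_{1/2}(z))\le\eta,\ \sup_{|t'-t|\le2}M_z(t')>\eta\Big\}.$$
On $\mathcal B\setminus\mathcal S$, alternative (I) holds. So $M_z(t)\le\eta/2$, and a crossing is completed within time $2$ of $t$. It follows that $\nu(\mathcal B)\le C\Pi$.

\smallskip\emph{Step 4: use of the vanishing criterion.} Let
$$\mathcal L=\{(\omega,t,z):Q_1(t,z)\text{ is charged},\ X(t)(B_{1/2}(z))\le\eta\}.$$
For fixed $(t,z)$, let $\tau$ be the first time after $t-1$ at which $M_z>\eta$. Let $E_{t,z}$ be the event that $Q_1^*(t,z)$ is charged before $\tau$. On $\mathcal L\setminus\mathcal B$ we have $\tau\ge t$, so Corollary \ref{c1} gives
$$\PP\big((\omega,t,z)\in\mathcal L\setminus\mathcal B\big)\le\PP(E_{t,z})/32.$$
On $E_{t,z}$ we have $M_z(t-1)\le\eta$, and there are $t'\in[t-1,t)$ and $\xi\in B_1(z)\cap\supp X(t')$. Unless $(\omega,t-1,z)\in\mathcal B$, we also have $M_z\le\eta$ on $[t-1,t+1]$. In that case the whole rectangle $(t',t'+\frac12]\times B_{1/2}(\xi)$ lies in $\mathcal L$. Thus
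$$\one_{E_{t,z}}\le\one_{\mathcal B}(t-1,z)+2\int_{t-1}^{t+1}\!\!\int_{B_2(z)}\one_{\mathcal L}.$$
Integrating, we obtain $\nu(\mathcal L)\le C\Pi+\frac12\nu(\mathcal L)$, and so $\nu(\mathcal L)\le C\Pi$.

At almost every point of $\{0<X\le\vartheta\}\setminus(\mathcal S\cup O_0)$ we have $\chi_0=1$, hence (I), and $X(t)(B_{1/2}(z))>0$. By lower semicontinuity, such a point belongs to $\mathcal L$. This proves \eqref{goal}.

\smallskip\emph{Step 5: iteration.} Fix $\vartheta$ so small that the term $\vartheta^2\nu\{0<X\le\vartheta\}$ can be absorbed in \eqref{goal}. In the original variables,
$$P(\vartheta\delta)\le C_1\sum_{j\ge0}2^{-j-1}\big[P(2k_j\delta)-P(\vartheta\delta)\big]+C_T\delta.$$
Widman's hole-filling argument \cite{W} now applies. With $q=C_1/(1+C_1)<1$,
$$P(\vartheta\delta)\le q\sum_{j\ge0}2^{-j-1}P(2k_j\delta)+C_T\delta.$$
Choose $\kappa\in(0,1)$ with $q_1:=q\sum_j2^{-j-1}(2k_j/\vartheta)^\kappa<1$. Since $P\le T$, the number $S=\sup_{\delta\ge\delta_1}\delta^{-\kappa}P(\delta)$ is finite for each $\delta_1>0$. It satisfies $S\le q_1S+C_T$, and the theorem follows as $\delta_1\to0$. All choices were uniform for $2\le m\le3$.
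\end{proof}

\section{Application to pathwise uniqueness}

Let $2<m\le3$, $\cO=(0,1)$, $0<\delta<1$ and $\ell=c_0\delta^{m-1}$. Put $q=(m-1)/2\le1$ and $\beta(k)=\sqrt m\,k^q$, so that $\beta(X)^2$ is the diffusion coefficient. We need an $H^1$ approximation of $\beta(X)$.

\begin{lemma}\label{l4}
For each solution $X$ there are an $H^1$-valued process $b$ and a function $\cH\ge1$ with $\int\cH\,d\nu\le C(T+|x|_1)$ such that, $\nu$-a.e.,
$$|b-\beta(X)|^3\le C\ell^{3/2}\cH,\qquad b'^2\le C\ell^{-1}\cH.$$
\end{lemma}

\begin{proof}
For $k\ge\delta$, let $\chi_k$ and $O_k$ correspond to $w=X-k$ and $s=s_k:=\sqrt\ell\,k^{1-q}$. These parameters are admissible in Lemma \ref{l3}. Let $\varrho(dk)=dk/s_k$ on $[\delta,\infty)$. Since $|k^q-u^q|\le k^{q-1}|k-u|$ for $u\ge0$, we have
\begin{equation}\label{rho}
\varrho\{k:|u-k|\le Rs_k\}\le4R,\qquad R>0.
\end{equation}
Put $h_k=\one_{O_k}(1+(X-k)^2/s_k^2+\ell^4\chi_k'^4)$ and $\cH=1+\int h_k\,\varrho(dk)$. By Lemma \ref{l3} and \eqref{rho},
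$$\int\cH\,d\nu\le CT+C|x|_1\int_\delta^\infty\ell k^{-2}dk\le C(T+|x|_1).$$
Let $A=\int\one_{O_k}\varrho(dk)$. By \eqref{rho}, at least half of this mass comes from levels $k$ with $|X-k|\ge As_k/8$. Hence $A^3\le128\,\cH$.

Define
$$b=\int_\delta^\infty\frac{d\beta}{dk}\,\chi_k\,dk=q\sqrt{m\ell}\int\chi_k\,\varrho(dk).$$
Off $O_k$ we have $\chi_k=\one_{\{X>k\}}$. So $|b-\beta(X)|\le\beta(\delta)+C\sqrt\ell A\le C\sqrt\ell\,\cH^{1/3}$. By H\"older's inequality,
$$\ell\sqrt\ell\int|\chi_k'|\,\varrho(dk)\le\sqrt\ell\,A^{3/4}\cH^{1/4}\le C\sqrt{\ell\cH}.$$
Truncating the integral which defines $b$ and passing to the limit, we conclude that $b\in H^1$, with the stated bound on $b'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $t\le T$. Let $w=X_1-X_2$, $S=X_1+X_2$ and $\beta_1=\beta(X_1)$. Write $X_1^m-X_2^m=aw$, where $a=m\int_0^1(X_2+\lambda w)^{m-1}d\lambda$. For $S>0$,
\begin{equation}\label{a}
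cS^{m-1}\le a\le CS^{m-1},\qquad|a-\beta_1^2|\le Ca|w|/S.
\end{equation}
Take $s=\theta\delta$ in \eqref{F}, with $0<\theta\le1$. Let $\chi$ and $O$ correspond to $w$, and put $e=(w-s\chi)\one_O=-s\ell^2\chi''$. Let $b$ and $\cH$ be given by Lemma \ref{l4} for $X_1$. Integration by parts gives
$$\int b^2\chi\chi''=-\int b^2\chi'^2-2\int bb'\chi\chi'\le\int b'^2.$$
On $O$ we have $aw-sb^2\chi=ae+s\chi(a-b^2)$. Hence Lemma \ref{A2} yields
\begin{equation}\label{key}
\E F(w(t))\le|(x_1-x_2)^+|_1+s\int b'^2d\nu+\frac1{s\ell^2}\int_O(\Gamma_1^++\Gamma_2^+)\,d\nu,
\end{equation}
where
$$\Gamma_1=-\tfrac12ae^2+s|a-\beta_1^2||e|+\tfrac14\ell w^2,\qquad \Gamma_2=-\tfrac12ae^2+s|\beta_1^2-b^2||e|.$$

We first estimate $\Gamma_1$. On $O$ we have $|w|\le|e|+s$. Suppose that $S>K_1\delta$, with $K_1$ large. Then $\ell\le a/4$, and \eqref{a} and Young's inequality give
$$\Gamma_1\le Cas^4/S^2+\ell s^2\le C\ell s^2.$$
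Here we used $as^2/S^2\le CS^{m-3}\delta^2\le C\ell$, which holds because $m\le3$. If $0<S\le K_1\delta$, then $\Gamma_1\le C\ell\delta^2$. If $S=0$, then $\Gamma_1=0$. By Theorem \ref{t2},
$$\int_O\Gamma_1^+d\nu\le C_T\,\ell\,(s^2+\delta^{2+\kappa}).$$

For $\Gamma_2$, put $D=|b-\beta_1|$, so that $|\beta_1^2-b^2|\le C\sqrt a\,D+D^2$. The first term is handled by $Cs\sqrt a\,D|e|\le\frac14ae^2+Cs^2D^2$. If $|e|\le2s$, then $sD^2|e|\le2s^2D^2$. If $|e|>2s$, then $a\ge c|e|^{m-1}$, and so $sD^2|e|\le\frac14ae^2+C(sD^2)^{1+1/m}$. Since $2+2/m\le3$, Lemma \ref{l4} gives
$$\Gamma_2\le C\big(s^2\ell+(s\ell)^{1+1/m}\big)\cH\le Cs\ell\delta\,\theta^{1/m}\cH.$$

Substituting into \eqref{key}, we arrive at
$$\E F(w(t))\le|(x_1-x_2)^+|_1+C_{T,x_1}\,\delta^{2-m}\big(\theta^{1/3}+\theta^{-1}\delta^\kappa\big).$$
Take $\theta=\delta^{3\kappa/4}$ and $m_*=2+\kappa/4$, where $\kappa$ is the exponent of Theorem \ref{t2} for the range $2\le m\le3$. For $m<m_*$, the error tends to $0$ with $\delta$. Testing \eqref{F} with fixed functions $\varphi$ shows that $\liminf_{\delta\to0}F(w(t))\ge w(t)^+(\cO)$. Fatou's lemma now gives \eqref{contr}. Pathwise uniqueness follows by symmetry and path continuity.
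\end{proof}

\section{Extension to nonlinear noise coefficients}

Consider
$$dX=(X^m)''dt+\sigma(X)\,dW,$$
where $\sigma$ is $\Lambda$-Lipschitz with $\Lambda\ge1$, $\sigma(0)=0$, and $\sigma(u)\ge\lambda u$ for $u\ge0$, with $\lambda>0$. Theorems \ref{t1}--\ref{t3} remain true, with constants, $\kappa$ and $m_*$ that also depend on $\lambda$ and $\Lambda$. These conditions on $\sigma$ are invariant under \eqref{scal}, and the proofs need three changes.

First, in \eqref{resc} replace $W_I$ by $\lambda W_I$ and take $\mu=\lambda^2/(2L)$. The covariation then has rate at least $2\mu\la X,\varphi\ra$, so \eqref{yeq} persists. In Lemma \ref{l2} take $t_*=32\lambda^{-2}L\log(1/d)$. Second, in Step 3 of Section 5 use $e^{-M_z/\Lambda^2}$. Third, everywhere else the noise enters only through upper bounds on quadratic variations, and these are multiplied by $\Lambda^2$.

\section{Appendix}

\begin{lemma}\label{A1}
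A solution, extended by zero, is a subsolution.
\end{lemma}

\begin{proof}
As a nonnegative distribution, $X(t)$ is a measure on $\cO$. A function $0\le\varphi\in C^2[0,1]$ is the sum of $\varphi(0)(1-\xi)$, $\varphi(1)\xi$ and a function admissible in \eqref{weak}. By symmetry it suffices to treat $\varphi=1-\xi$.

The functions $\varphi_n=(1-\xi)-(1-\xi)^n$ are admissible and concave, and they increase to $\varphi$ on $\cO$. Thus
$$A_n(t)=\la x,\varphi_n\ra+\int_0^t\la X\varphi_n,dW\ra-\la X(t),\varphi_n\ra$$
is nonnegative and nondecreasing. Along a subsequence, the stochastic integrals converge locally uniformly, a.s. So the limit $A(t)$ is nonnegative and nondecreasing, and in particular $\la X(t),\varphi\ra<\infty$. Since $\la X,\varphi\ra$ is lower semicontinuous, $A$ is upper semicontinuous, and hence right-continuous.
\end{proof}

\begin{lemma}\label{A2}
Let $F$ be given by \eqref{F}, and let $p=m+1$.
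\begin{itemize}
\item[\rm(j)] For $w\in L^2$, the maximizer $\chi$ belongs to $H^2$ and \eqref{off} holds.
\item[\rm(jj)] Let $w\in L^p(\nu)$ be a continuous adapted $H^{-1}$-valued process with deterministic $w(0)\in L^1$. Assume that $dw=f''dt+g\,dW$ in the sense of \eqref{weak}, with progressively measurable $f\in L^{p/m}(\nu)$ and $g\in L^2(\nu)$. Then, for $t\le T$,
$$\E F(w(t))\le|w(0)^+|_1+\E\int_0^t\!\!\int_\cO\Big(f\chi''+\frac{g^2}{4s\ell}\one_O\Big)d\xi\,dt'.$$
\end{itemize}
\end{lemma}

\begin{proof}
We use the classical penalization of obstacle problems. Let $\pi(r)=(r-1)_+^3-(-r)_+^3$ and $j_n(r)=sr+n\pi(r)$. Define $F_n$ by removing the constraint in \eqref{F} and subtracting $n\int_\cO\int_0^{\varphi}\pi(r)\,dr\,d\xi$. Then $F_n\downarrow F\ge0$. The maximizers $\chi_n\in H^1_0$ converge to $\chi$ weakly in $H_0^1$, hence uniformly, and they solve
$$j_n(\chi_n)-s\ell^2\chi_n''=w.$$
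The left-hand side is a $C^2$ diffeomorphism from $H_0^1$ onto $H^{-1}$. So $F_n\in C^3(H^{-1})$, its derivatives are bounded on bounded sets, and
$$DF_n=\chi_n,\qquad D^2F_n=G_n:=\big(j_n'(\chi_n)-s\ell^2\partial_\xi^2\big)^{-1}.$$
Testing the equation with powers of $j_n(\chi_n)$ gives, for $2\le q<\infty$,
\begin{equation}\label{Lp}
|j_n(\chi_n)|_q\le|w|_q,\qquad s\ell^2|\chi_n''|_q\le2|w|_q.
\end{equation}

(j) By \eqref{Lp}, $\chi\in H^2$, and $n\pi(\chi_n)$ converges weakly in $L^2$ to $\lambda=w-s\chi+s\ell^2\chi''$. Uniform convergence shows that $\lambda\ge0$ on $\{\chi>0\}$ and $\lambda\le0$ on $\{\chi<1\}$. As $O=\{\lambda=0\}$, and $\chi''=0$ a.e. on the level sets of $\chi$, \eqref{off} follows.

(jj) We first show that, for $w\in L^2$,
\begin{equation}\label{G}
G_n(\xi,\xi)\le\frac1{2s\ell},\qquad G_n(\xi,\xi)\to0\quad\text{for a.e. }\xi\notin O.
\end{equation}
The function $\gamma_n=G_n(\cdot,\xi)$ satisfies
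$$\int\big(j_n'(\chi_n)\gamma_n^2+s\ell^2\gamma_n'^2\big)=\gamma_n(\xi),\qquad\gamma_n(\xi)^2\le|\gamma_n|_2|\gamma_n'|_2.$$
This gives the first bound, and it shows that the $\gamma_n$ are equicontinuous. For a.e. $\xi\notin O$ and every interval $J$ centred at $\xi$, we have
$$\liminf_n\int_Jn|\pi(\chi_n)|\ge\int_J|\lambda|>0.$$
Moreover, $|\pi(r)|\le\dist(r,[0,1])\,\pi'(r)$, and $\dist(\chi_n,[0,1])\to0$ uniformly. Hence $\int_Jj_n'(\chi_n)\to\infty$. Since $\int j_n'(\chi_n)\gamma_n^2$ is bounded, equicontinuity forces $\gamma_n(\xi)\to0$.

Let $P_h$ be the Dirichlet heat semigroup. The process $P_hw$ is an It\^o process in $H^{-1}$, with drift $(P_hf)''$. Its noise coefficient is $P_hM_g$, where the multiplication operator $M_g:L^2\to H^{-1}$ has Hilbert--Schmidt norm at most $C|g|_2$. Apply It\^o's formula to $F_n(P_hw)\ge0$, and remove the local martingale by localization and Fatou's lemma.

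Now let $h\to0$. The map $w\mapsto\chi_n''$ is continuous in $L^p$, and $P_hM_g\to M_g$ in Hilbert--Schmidt norm. By \eqref{Lp}, all integrands are dominated by $C_{s,\ell}(|f|_{p/m}|w|_p+|g|_2^2)$. We obtain
$$\E F_n(w(t))\le F_n(w(0))+\E\int_0^t\!\!\int_\cO\Big(f\chi_n''+\frac12G_n(\xi,\xi)g^2\Big)d\xi\,dt'.$$
Finally, let $n\to\infty$. We use the same domination, the weak convergence $\chi_n''\to\chi''$ in $L^p$, \eqref{G}, and $F(w(0))\le|w(0)^+|_1$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BDR} V. Barbu, G. Da Prato, M. R\"ockner, Finite time extinction of solutions to fast diffusion equations driven by linear multiplicative noise, J. Math. Anal. Appl. 389 (2012).
\bibitem{BR12} V. Barbu, M. R\"ockner, Localization of solutions to stochastic porous media equations: finite speed of propagation, Electron. J. Probab. 17 (2012).
\bibitem{BR15} V. Barbu, M. R\"ockner, An operatorial approach to stochastic partial differential equations driven by linear multiplicative noise, J. Eur. Math. Soc. 17 (2015).
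\bibitem{DGG} K. Dareiotis, M. Gerencs\'er, B. Gess, Porous media equations with multiplicative space-time white noise, Ann. Inst. H. Poincar\'e Probab. Statist. 57 (2021); arXiv:2002.12924.
\bibitem{FG} J. Fischer, G. Gr\"un, Finite speed of propagation and waiting times for the stochastic porous medium equation: a unifying approach, SIAM J. Math. Anal. 47 (2015).
\bibitem{G13} B. Gess, Finite speed of propagation for stochastic porous media equations, SIAM J. Math. Anal. 45 (2013).
\bibitem{G15} B. Gess, Finite time extinction for stochastic sign fast diffusion and self-organized criticality, Comm. Math. Phys. 335 (2015).
\bibitem{GSU} G. Gr\"un, M. Sauerbrey, J. Utley, Finite speed of propagation and waiting time phenomena for stochastic porous media equations with nonlinear conservative noise, arXiv:2608.30548.
\bibitem{K97} N. V. Krylov, On a result of C. Mueller and E. Perkins, Probab. Theory Related Fields 108 (1997).
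\bibitem{Ku} T. G. Kurtz, Weak and strong solutions of general stochastic models, Electron. Commun. Probab. 19 (2014).
\bibitem{LXY} P.-S. Li, J. Xiong, X. Yang, Pathwise uniqueness for the stochastic heat equation with a $3/4$-H\"older diffusion coefficient, arXiv:2611.26544.
\bibitem{M91} C. Mueller, On the support of solutions to the heat equation with noise, Stochastics Stochastics Rep. 37 (1991).
\bibitem{MMP14} C. Mueller, L. Mytnik, E. Perkins, Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients, Ann. Probab. 42 (2014).
\bibitem{MMP17} C. Mueller, L. Mytnik, E. Perkins, On the boundary of the support of super-Brownian motion, Ann. Probab. 45 (2017).
\bibitem{MP92} C. Mueller, E. Perkins, The compact support property for solutions to the heat equation with noise, Probab. Theory Related Fields 93 (1992).
\bibitem{MP11} L. Mytnik, E. Perkins, Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case, Probab. Theory Related Fields 149 (2011).
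\bibitem{W} K.-O. Widman, H\"older continuity of solutions of elliptic systems, Manuscripta Math. 5 (1971).
\bibitem{N1} \emph{Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion}, arXiv:2612.17220.
\bibitem{N2} \emph{Pathwise uniqueness and nonuniqueness for the nonnegative stochastic heat equation}, arXiv:2612.24333.
\end{thebibliography}

\end{document}
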